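\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{notation}{Notation}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Hecke eigenvalues along quadratic polynomials]{Signs and moments of Hecke eigenvalues along quadratic polynomials}
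\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hecke eigenvalues of a non-CM newform at the values of an irreducible quadratic polynomial are shown to take each sign a positive proportion of the time, unless they vanish identically. The order of magnitude of all their absolute moments is also determined.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The signs of the Hecke eigenvalues $\lambda(n)$ of a holomorphic newform are well understood when $n$ runs over all integers. Lau--Wu~\cite{LW} showed that each sign occurs for a positive proportion of $n$, and Matom\"aki--Radziwi\l\l~\cite{MR} showed that the non-zero values are equally divided between the two signs. Much less is known along a polynomial $Q$. For monic quadratic $Q$ and even weight at least $4$, Blomer~\cite{Bl} proved that
\begin{equation}\label{eq:blomer}
\sum_{n\leq X}\lambda(Q(n))\ll X^{6/7+\epsilon},
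\end{equation}
and such sums were studied further by Templier--Tsimerman~\cite{TT}. Upper bounds for the sum of $|\lambda(Q(n))|$, saving a small power of $\log X$, are due to Chiriac--Yang~\cite{CY} and Woo~\cite{Woo}.

These results leave open how often $\lambda(Q(n))$ takes each sign, and whether the power saving in~\eqref{eq:blomer} comes from cancellation or from the terms being tiny. The difficulty is that $Q(n)$ can have a prime factor much larger than $n$. The primes that arise in this way are too sparse for the Sato--Tate law to say anything about them. For irreducible quadratic $Q$ we prove that both signs have positive density in Theorem~\ref{thm:signs}, and we find the order of every moment in Theorem~\ref{thm:moments}. We know of no earlier positive density result for these signs, and of no earlier lower bound of the right order for the moments.

\subsection{The signs}
Throughout the paper
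\[
f(z)=\sum_{n\geq1}\lambda(n)n^{(k-1)/2}e(nz)
\]
is a normalised newform of weight $k\geq2$, level $L$ and trivial character, without complex multiplication. Thus $\lambda$ is real and multiplicative, and $|\lambda(n)|\leq\tau(n)$ by Deligne's bound. We put $\lambda(x)=0$ if $x$ is not a positive integer.

\begin{definition}[Admissible polynomials]\label{def:adm}
A quadratic polynomial $Q\in\Z[x]$ is \emph{admissible} if it is irreducible over $\mathbb Q$, has positive leading coefficient, and satisfies $\lambda(Q(n_0))\neq0$ for at least one integer $n_0$.
\end{definition}

\begin{example}
The polynomial $x^2+1$ is admissible for every $f$, because $\lambda(1)=1$. Our results therefore apply to Ramanujan's function at $n^2+1$, and to the coefficients at $n^2+1$ of any non-CM elliptic curve over $\mathbb Q$.
\end{example}

\begin{example}
If $4\mid L$ then $\lambda$ vanishes on the even integers, so $x^2+x+2$ is not admissible. Hence the last condition in Definition~\ref{def:adm} cannot be dropped.
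\end{example}

\begin{theorem}[The signs]\label{thm:signs}
Let $Q$ be admissible. There is $c=c(f,Q)>0$ such that for all large $X$ one has
\[
\#\{n\leq X:\lambda(Q(n))>0\}\geq cX\quad\text{and}\quad\#\{n\leq X:\lambda(Q(n))<0\}\geq cX.
\]
\end{theorem}

\begin{remark}[The method]
Following Erd\H os~\cite{Er} and Wolke~\cite{Wo}, we write $Q(n)=mb$, where $m$ collects the primes below a small power of $X$ and $b$ has a bounded number of prime factors. For each $m$ separately we show that the sum of $\lambda(b)$ is smaller than the sum of $|\lambda(b)|$. Comparing a sifted sum with the sifted sum of absolute values is the strategy of Fouvry--Michel~\cite{FM} for the signs of Kloosterman sums. Here the comparison is uniform for $m$ up to a power of $X$, and summing over $m$ recovers the logarithm that the sieve loses.
\end{remark}

\subsection{The moments}
Let $\rho(d)$ be the number of roots of $Q$ modulo $d$, and denote the absolute moments of the Sato--Tate measure by
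\[
\mathfrak m(\nu):=\frac1{2\pi}\int_{-2}^2|t|^\nu\sqrt{4-t^2}\,dt.
\]
Thus $\mathfrak m(1)=8/(3\pi)$, $\mathfrak m(2)=1$ and $\mathfrak m(4)=2$.

\begin{theorem}[The moments]\label{thm:moments}
Let $Q$ be admissible and fix $\nu>0$. For all large $X$ we have
\begin{equation}\label{eq:moments}
\sum_{n\leq X}|\lambda(Q(n))|^\nu\asymp X\exp\Big(\sum_{p\leq X}\frac{\rho(p)(|\lambda(p)|^\nu-1)}p\Big).
\end{equation}
The right-hand side is $X(\log X)^{\mathfrak m(\nu)-1+o(1)}$, and it has order $X(\log X)^{\mathfrak m(\nu)-1}$ when $\nu$ is an even integer. In particular, $\sum_{n\leq X}\lambda(Q(n))^2\asymp X$.
\end{theorem}

The upper bound in~\eqref{eq:moments} is known, and the lower bound is the new part. The case $\nu=1$ shows that the saving in~\eqref{eq:blomer} is due to changes of sign.

\begin{remark}[General lower bounds]
The lower bounds of Wolke~\cite{Wo} and Chan--Koymans--Pagano--Sofos~\cite[Theorem 1.13]{CKPS} apply to multiplicative functions that are bounded away from $0$ on the primes. By the Sato--Tate law, $|\lambda|^\nu$ is never such a function. The absence of a general lower bound for polynomial values is discussed by Woo~\cite[Remark 2.6]{Woo}. We get around it by producing many $n\leq X$ for which $Q(n)$ has no prime factor above $X^{1-\epsilon}$, in the spirit of Dartyge~\cite{Da}. Matching bounds for the moments of Kloosterman sums over the modulus were recently found by Jiang--Lau~\cite{JL} and Xi~\cite{Xi}.
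\end{remark}

\begin{remark}[Limitations]
One expects the two signs to have equal density, and one expects an asymptotic formula in~\eqref{eq:moments}. We prove neither. Our arguments also do not extend to polynomials of degree at least $3$.
\end{remark}

\begin{notation}
The letters $p,p'$ denote primes, and $e(x)=\exp(2\pi ix)$. We write $\tau(n)$ for the number of divisors of $n$ and $\omega(n)$ for the number of its distinct prime factors. Its least and greatest prime factors are $P^-(n)$ and $P^+(n)$, with $P^-(1)=\infty$ and $P^+(1)=1$. The parameter $X$ is always large. Implied constants may depend on $f$, $Q$ and $\nu$, but never on $m$. The symbols below keep their meaning once they are introduced.
\begin{center}
\begin{tabular}{|l|l|}\hline
Symbols & Introduced in\\\hline
$a_0,a_1,a_2$ & Definition~\ref{def:red}\\\hline
$g,\ g_m,\ V_m,\ X_m,\ \cA(m,y)$ & Equations~\eqref{eq:g}--\eqref{eq:A}\\\hline
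$B,\ \xi_d^\pm$ & Lemma~\ref{lem:fund}\\\hline
$C_0$ & Lemma~\ref{lem:div}\\\hline
$\beta,\ \cP,\ \Psi,\ E(q)$ & Lemma~\ref{lem:bilinear}\\\hline
$W,\ A$ & Proposition~\ref{prop:signed}\\\hline
$\delta,\ \eta$ & Proposition~\ref{prop:lower}\\\hline
\end{tabular}
\end{center}
\end{notation}

\section{Preliminary lemmas}\label{s:prelim}

The lemmas of this section fall into three groups. Lemmas~\ref{lem:primes}--\ref{lem:reduce} give the upper bound and remove the local difficulties. Lemmas~\ref{lem:fund}--\ref{lem:brun} come from sieve theory. Lemmas~\ref{lem:weyl}--\ref{lem:bilinear} count multiples of moduli larger than $X$ among the values of $Q$, and are needed only in \S\ref{s:lower}.

In the first two lemmas $Q\in\Z[x]$ is any irreducible quadratic with positive leading coefficient. For all but finitely many $p$ we have $\rho(p)=1+\chi(p)$, where $\chi$ is the quadratic character of its splitting field. Hence, for a constant $c_Q$,
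\begin{equation}\label{eq:mertens}
\sum_{p\leq x}\frac{\rho(p)}p=\log\log x+c_Q+O\Big(\frac1{\log x}\Big).
\end{equation}

\begin{lemma}\label{lem:primes}
\begin{enumerate}
\item The sum of $1/p$ over the primes with $\lambda(p)=0$ converges.
\item For fixed $\eta_0>0$, at most $(\eta_0+o(1))\pi(x)$ primes $p\leq x$ have $|\lambda(p)|<\eta_0$.
\item For fixed $\nu>0$ one has
\[
\sum_{p\leq x}\frac{\rho(p)|\lambda(p)|^\nu}p=(\mathfrak m(\nu)+o(1))\log\log x.
\]
If $\nu$ is an even integer then the sum is $\mathfrak m(\nu)\log\log x+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Serre~\cite[Th\'eor\`eme 15]{Se} proved that $O(x/(\log x)^{1+c})$ primes $p\leq x$ have $\lambda(p)=0$, for some $c>0$. This gives (1). Part (2) follows from the Sato--Tate law~\cite{BGHT}, as the Sato--Tate density on $[-2,2]$ is at most $1/\pi$.

By Newton--Thorne~\cite{NT}, each $\mathrm{Sym}^jf$ with $j\geq1$ is cuspidal automorphic. For $\psi\in\{1,\chi\}$ the function $L(s,\mathrm{Sym}^jf\otimes\psi)$ is therefore holomorphic and non-zero at $s=1$, by~\cite{JS}. Taking logarithms at $s=1+1/\log x$ and using $|\lambda(p^j)|\leq j+1$ gives
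\[
\sum_{p\leq x}\frac{\psi(p)\lambda(p^j)}p=O_j(1).
\]
For $p\nmid L$, a given polynomial in $\lambda(p)$ is a fixed linear combination of the $\lambda(p^j)$ with $j\geq0$, and the coefficient of $\lambda(1)$ is its Sato--Tate mean. This proves (3) for even $\nu$. The general case follows on approximating $|t|^\nu$ uniformly by polynomials on $[-2,2]$.
\end{proof}

\begin{lemma}\label{lem:upper}
The upper bound in~\eqref{eq:moments} holds. In particular, $\sum_{n\leq X}|\lambda(Q(n))|=o(X)$.
\end{lemma}

\begin{proof}
Let $F$ be multiplicative with $0\leq F\leq\tau^\nu$. For a suitable $p_0=p_0(Q)$ we have
\[
\sum_{\substack{n\leq X\\Q(n)>0}}F(Q(n))\ll X\prod_{p_0<p\leq X}\Big(1-\frac{\rho(p)}p\Big)\sum_{d\leq X}\frac{F(d)\rho(d)}d.
\]
This is a special case of~\cite[Theorem 1.9]{CKPS}. Bounds of this shape go back to Nair~\cite{Na}, and we quote this version because it allows fixed prime divisors. Its hypotheses hold with the density function $\rho(d)/d$, since $\rho(p^e)$ is bounded in terms of $Q$ and
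\[
\#\{n\leq X:d\mid Q(n)\}=X\rho(d)/d+O(d).
\]
Now take $F=|\lambda|^\nu$ and bound the sum over $d$ by its Euler product. The last claim follows from~\eqref{eq:mertens}, Lemma~\ref{lem:primes}(3) and $\mathfrak m(1)<1$.
\end{proof}

\begin{definition}[Reduced polynomials]\label{def:red}
An irreducible quadratic $Q=a_2x^2+a_1x+a_0$ is \emph{reduced} if the $a_i$ are positive integers, $a_1$ is even, $\rho(2)=\rho(3)=0$, and $\rho(p^e)=\rho(p)\in\{0,2\}$ for all primes $p$ and all $e\geq1$.
\end{definition}

\begin{lemma}\label{lem:reduce}
It suffices to prove Theorem~\ref{thm:signs} and the lower bound in~\eqref{eq:moments} for reduced polynomials.
\end{lemma}

\begin{proof}
Let $Q$ be admissible and put $m_0=Q(n_0)$, so that $m_0\geq1$ and $\lambda(m_0)\neq0$. Let $\Pi$ be the product of the primes that divide $6m_0$, the leading coefficient of $Q$ or its discriminant. Choose a large $n_1\equiv n_0\pmod{m_0\Pi}$ and set
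\[
Q_1(x):=Q(n_1+m_0\Pi x)/m_0.
\]
Then $Q_1$ has positive integer coefficients and $Q_1\equiv1\pmod\Pi$ coefficientwise. Its leading coefficient and discriminant are units at every $p\nmid\Pi$, so $Q_1$ is reduced by Hensel's lemma. Its values are coprime to $m_0$, whence
\[
\lambda(Q(n_1+m_0\Pi n))=\lambda(m_0)\lambda(Q_1(n))\qquad(n\geq1).
\]
Finally, $Q$ and $Q_1$ have the same number of roots modulo each $p\nmid\Pi$, and the right-hand side of~\eqref{eq:moments} keeps its order when $X$ is multiplied by a constant.
\end{proof}

\emph{From now on $Q$ is reduced.} For $m\in\N$ with $\rho(m)>0$ define
\begin{equation}\label{eq:g}
g(d):=\frac{\rho(d)}d,\quad g_m(d):=\frac{g(md)}{g(m)},\quad V_m(y):=\prod_{p<y}(1-g_m(p)),\quad X_m:=Xg(m)V_m(X),
\end{equation}
and
\begin{equation}\label{eq:A}
\cA(m,y):=\{n\in\N:\ m\mid Q(n),\ P^-(Q(n)/m)\geq y\}.
\end{equation}
The function $g_m$ is multiplicative. We have $g_m(p^e)=p^{-e}$ if $p\mid m$, and $g_m(p^e)=g(p^e)$ otherwise. Hence $g_m\leq g$ and $g_m(p)\leq2/5$. By~\eqref{eq:mertens}, uniformly in $m$ and $2\leq y\leq y'$,
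\begin{equation}\label{eq:V}
1\leq\frac{V_m(y)}{V_m(y')}\ll\frac{\log y'}{\log y},\qquad V_m(y)\gg\frac1{\log y},\qquad X_m\gg\frac{Xg(m)}{\log X}\geq\frac X{m\log X}.
\end{equation}

By~\eqref{eq:V} the functions $g_m$ have sieve dimension $1$, uniformly in $m$. The next statement is therefore a case of~\cite[Lemma 6.3]{IK}.

\begin{lemma}[Fundamental lemma]\label{lem:fund}
There is $B=B(Q)\geq1$ with the following property. For every $y\geq2$ there are real numbers $\xi_d^\pm\in[-1,1]$, supported on square-free $d\leq y^B$ with $P^+(d)<y$, such that for all $b\in\N$ and all $m$ with $\rho(m)>0$ one has
\[
\sum_{d\mid b}\xi_d^-\leq\one_{P^-(b)\geq y}\leq\sum_{d\mid b}\xi_d^+,\qquad\frac12V_m(y)\leq\sum_d\xi_d^\pm g_m(d)\leq2V_m(y).
\]
\end{lemma}

\begin{lemma}\label{lem:sieve}
Fix $\epsilon>0$. If $Y$ is large, $m\leq Y^{1-\epsilon}$, $\rho(m)>0$ and $2\leq y\leq Y$, then
\[
\#(\cA(m,y)\cap[1,Y])\ll_\epsilon Yg(m)V_m(y).
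\]
\end{lemma}

\begin{proof}
We have
\[
\#\{n\leq Y:md\mid Q(n)\}=Yg(m)g_m(d)+O(\rho(m)\tau(d)).
\]
Use the weights $\xi_d^+$ attached to $y_1=\min\{y,Y^{\epsilon/(4B)}\}$. The resulting bound is
\[
2Yg(m)V_m(y_1)+O_\epsilon(\rho(m)Y^{\epsilon/2}).
\]
By~\eqref{eq:V} we have $V_m(y_1)\ll_\epsilon V_m(y)$ and $Yg(m)V_m(y)\gg\rho(m)Y^\epsilon/\log Y$, which completes the proof.
\end{proof}

\begin{lemma}\label{lem:div}
There is an absolute constant $C_0>0$ such that, uniformly for $X\leq Y\leq X^2$, $1<y\leq X$ and $m\leq X^{1/4}$ with $\rho(m)>0$,
\[
\sum_{\substack{n\in\cA(m,y)\\n\leq Y}}\tau(Q(n)/m)^3\ll\frac YX\,X_m\Big(\frac{\log X}{\log y}\Big)^{C_0}.
\]
\end{lemma}

\begin{proof}
We first recall an inequality of van der Corput type (compare~\cite{La}): every $b\in\N$ has a divisor $d\leq b^{1/20}$ with $\tau(b)\ll\tau(d)^{100}$. For each $p^e\,\|\,b$ with $e\geq20$, put $p^{[e/20]}$ into $d$ and note that
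\[
e+1\leq20([e/20]+1)\leq([e/20]+1)^6.
\]
If $b$ has $r$ other prime factors, put the $[r/20]$ smallest of them into $d$. These $r$ primes contribute at most $20^r\ll2^{100[r/20]}$ to $\tau(b)$, so the inequality follows.

We may assume that $y\geq2$. Apply the inequality to $b=Q(n)/m\leq X^5$. The sum in the lemma is then
\[
\ll\sum_{\substack{d\leq X^{1/4}\\P^-(d)\geq y}}\tau(d)^{300}\,\#(\cA(md,y)\cap[1,Y])\ll Yg(m)V_m(y)\sum_{\substack{d\leq X^{1/4}\\P^-(d)\geq y}}\tau(d)^{300}g(d).
\]
Here we omitted the $d$ with $\rho(d)=0$, and used Lemma~\ref{lem:sieve} together with $V_{md}(y)=V_m(y)$. The last sum is $\ll(\log X/\log y)^{2^{301}}$, and~\eqref{eq:V} concludes the proof.
\end{proof}

Since $\lambda$ changes sign, upper and lower bound sieves cannot be applied to it directly. We use instead a pointwise form of Brun's sieve, similar to one used by Matom\"aki--Merikoski~\cite{MM}.

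\begin{lemma}\label{lem:brun}
Let $Z>1$, $R\in\N$ and $0<\alpha<1$. Put $Z_r=Z$ for $r\leq R$ and $Z_r=Z^{\alpha^{r-R}}$ for $r>R$. Let $\cD$ consist of $1$ and all products $p_1\cdots p_j$ of primes $p_1>\dots>p_j$ with $p_r<Z_r$ for every $r\leq j$. Then each $d\in\cD$ is at most $Z^{R+1/(1-\alpha)}$, and for all $b\in\N$ one has
\[
\Big|\one_{P^-(b)\geq Z}-\sum_{d\in\cD,\ d\mid b}\mu(d)\Big|\leq\tau(b)^2\sum_{r>R}2^{-r}\one_{P^-(b)\geq Z_r}.
\]
\end{lemma}

\begin{proof}
The first claim follows from $d\leq\prod_rZ_r$. The difference to be bounded is the sum of $\mu(d)$ over the square-free divisors $d=p_1\cdots p_j\notin\cD$ of $b$ with $Z>p_1>\dots>p_j$. Group these according to $p_1,\dots,p_r$, where $r$ is the least index with $p_r\geq Z_r$. Necessarily $r>R$. The remaining factor of $d$ runs over all square-free divisors of $b$ made of primes below $p_r$. Hence each group contributes $(-1)^r\one_{P^-(b)\geq p_r}$. For given $r$ the number of groups is at most
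\[
\binom{\omega(b)}r\leq2^{-r}3^{\omega(b)}\leq2^{-r}\tau(b)^2.\qedhere
\]
\end{proof}

For $j\in\Z$ let $\rho_j(q):=\sum_ue(ju/q)$, where $u$ runs over the roots of $Q$ modulo $q$. We shall use the standard bound $\sum_{q\leq K}\rho(q)\ll K$.

\begin{lemma}\label{lem:weyl}
For all integers $j\neq0$ and $d\geq1$, and all $K\geq1$, we have
\[
\sum_{q\leq K}\rho_j(dq)\ll|j|\,d\,K^{24/25}.
\]
\end{lemma}

\begin{proof}
By conjugation we may take $j>0$. Consider the sum over a dyadic range $K<q\leq2K$. If the discriminant is negative and $j\leq dK$, then Duke--Friedlander--Iwaniec~\cite[Proposition 1]{DFI} bound it by
\[
O_\epsilon\big(\gcd(j,d)^{1/20}d^{1/20}K^{19/20+\epsilon}\big).
\]
If the discriminant is positive, then Ngo~\cite[Theorem 1.1]{Ngo}, refining T\'oth~\cite{To}, bounds it by
\[
O_\epsilon\big(((jd)^{1/13}K^{12/13}+j)(dK)^\epsilon\big).
\]
If $j>dK$ the trivial bound $O(dK)$ suffices. Now add up the dyadic ranges.
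\end{proof}

The passage from Lemma~\ref{lem:weyl} to a bilinear estimate follows Iwaniec~\cite{Iw} and~\cite{DFI}. We give the details because we need it for every reduced $Q$.

\begin{lemma}\label{lem:bilinear}
Let $\beta=10^{-3}$ and let $\cP$ be the set of primes in $(X^{3\beta/2},X^{7\beta/4}]$. Fix a smooth non-zero function $\Psi:\mathbb R\to[0,1]$ supported in $[1/2,1]$, and put
\[
E(q):=\sum_{n:\ q\mid Q(n)}\Psi(n/X)-X\widehat\Psi(0)g(q).
\]
Then
\[
\sum_{q\leq X^{1-\beta}}\Big|\sum_{p\in\cP,\ p\nmid q}E(pq)\Big|\ll X^{1-\beta/8}.
\]
\end{lemma}

\begin{proof}
Write $K=X^{1-\beta}$. For a root $u$ of $Q$ modulo $q\leq K$ and a prime $p\in\cP$ with $p\nmid q$, let
\[
E(q,u;p):=\sum_{u'}\Big(\sum_{n\equiv u'\ (\mathrm{mod}\ pq)}\Psi(n/X)-\frac{X\widehat\Psi(0)}{pq}\Big),
\]
where $u'$ runs over the at most two roots modulo $pq$ that reduce to $u$. Then $E(pq)=\sum_uE(q,u;p)$, and $E(q,u;p)\ll1$ because $\Psi$ has bounded variation. Put $\phi(t)=t\widehat\Psi(t)$, which is a Schwartz function. Since $X/(pq)\geq X^{-3\beta/4}$, Poisson summation gives
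\begin{equation}\label{eq:poisson}
E(q,u;p)=\sum_{0<|\ell|\leq X^\beta}\frac1\ell\,\phi\Big(\frac{\ell X}{pq}\Big)\sum_{u'}e\Big(\frac{\ell u'}{pq}\Big)+O(X^{-10}).
\end{equation}
By Cauchy's inequality, the square of the sum in the lemma is
\begin{equation}\label{eq:cauchy}
\ll K\sum_{p,p'\in\cP}\ \sum_{\substack{q\leq K\\\gcd(q,pp')=1}}\ \sum_uE(q,u;p)E(q,u;p').
\end{equation}
The terms with $p=p'$ contribute $O(K^2X^{7\beta/4})=O(X^{2-\beta/4})$.

Now let $p\neq p'$ and insert~\eqref{eq:poisson}. Pairs of roots modulo $pq$ and $p'q$ that agree modulo $q$ correspond to roots modulo $pp'q$. Up to a negligible error, the sum over $q$ and $u$ is therefore
\[
\sum_{0<|\ell|,|\ell'|\leq X^\beta}\frac1{\ell\ell'}\sum_{\substack{q\leq K\\\gcd(q,pp')=1}}\phi\Big(\frac{\ell X}{pq}\Big)\overline{\phi\Big(\frac{\ell'X}{p'q}\Big)}\rho_j(pp'q),\qquad j=\ell p'-\ell'p.
\]
Here $j\neq0$ because $0<|\ell|<p$, and $|j|\ll X^{11\beta/4}$. As a function of $q$, the product of the two factors $\phi$ is bounded and has total variation $O(1)$. Remove the coprimality condition by M\"obius inversion, sum by parts, and apply Lemma~\ref{lem:weyl} with $d\leq(pp')^2\leq X^{7\beta}$. This bounds the last display by $O(X^{10\beta+24/25})$. The terms with $p\neq p'$ thus contribute $O(KX^{14\beta+24/25})=O(X^{2-\beta})$ to~\eqref{eq:cauchy}.
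\end{proof}

\section{The signed sum}\label{s:signed}

We need a form of~\eqref{eq:blomer} in arithmetic progressions, in which the dependence on the modulus is polynomial.

\begin{proposition}\label{prop:signed}
Let
\[
W(n):=\exp\Big(-\log^2\frac{2a_2n+a_1}X\Big).
\]
There is $A=A(k)>0$ such that for all $m,d\in\N$ one has
\[
\sum_{\substack{n\geq1\\md\mid Q(n)}}\lambda(Q(n)/m)W(n)\ll(md)^AX^{7/8}.
\]
\end{proposition}

As in Sarnak~\cite{Sa} and Templier--Tsimerman~\cite{TT}, we integrate the product of $f$ and a theta series against a Poincar\'e series. We continue the integral by Selberg's resolvent method, as in Goldfeld--Sarnak~\cite{GS}, because this makes the dependence on the level visible. The exceptional eigenvalue $3/16$ could produce a main term, and Lemma~\ref{lem:upper} will show that it does not.

\subsection{The spectral gap}
Let $z=x+iy$ lie in the upper half-plane $\mathbb H$, and let $\theta(z)=\sum_{n\in\Z}e(n^2z)$. For $\gamma\in\Gamma_0(4)$ put
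\[
j(\gamma,z)=\theta(\gamma z)/\theta(z),\qquad J=j/|j|.
\]
Let $4\mid M$, let $\Gamma=\Gamma_1(M)$, and let $\kappa\in\{1/2,3/2,5/2,\dots\}$. Denote by $\mathcal H_\kappa$ the Hilbert space of functions that satisfy
\[
F(\gamma z)=J(\gamma,z)^{2\kappa}F(z)\qquad(\gamma\in\Gamma)
\]
and are square-integrable on $\Gamma\backslash\mathbb H$ for the measure $y^{-2}dx\,dy$. The Laplacian
\[
\Delta_\kappa=y^2(\partial_x^2+\partial_y^2)-i\kappa y\,\partial_x
\]
is essentially self-adjoint on $\mathcal H_\kappa$. We use the following known fact.

\begin{lemma}\label{lem:gap}
The spectrum of $-\Delta_\kappa$ on $\mathcal H_\kappa$ is contained in
\[
[15/64,\infty)\cup\{\sigma(1-\sigma):\sigma=3/4,\,5/4,\,7/4,\dots\}.
\]
\end{lemma}

\begin{proof}
Decompose $\mathcal H_\kappa$ under the characters of $\Gamma_0(M)/\Gamma_1(M)$. The continuous spectrum lies in $[1/4,\infty)$. For $\kappa\in\{1/2,3/2\}$ every eigenvalue other than $3/16$ is at least $15/64$, by the Shimura correspondence and Selberg's bound. See~\cite{GS} and~\cite[\S3]{TT}, and see~\cite[\S2]{Bl} for a stronger statement with arbitrary character. For larger $\kappa$, the Maass lowering operator sends an eigenfunction of weight $\kappa$ to one of weight $\kappa-2$ with the same eigenvalue, unless it annihilates it. In that case the eigenvalue is $\frac\kappa2(1-\frac\kappa2)$. The lemma follows by induction.
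\end{proof}

\subsection{A Dirichlet series}
Put $h=4a_0a_2-a_1^2$, so that $-h$ is not a square.

\begin{lemma}\label{lem:dirichlet}
For $t,q\in\N$ and $r\in\Z$, the series
\[
D(w):=\sum_{\substack{N\geq1\\N\equiv r\ (\mathrm{mod}\ q)}}\lambda\Big(\frac{N^2+h}t\Big)N^{-w}
\]
continues holomorphically to $\re w>3/4$. We have
\[
D(w)\ll(tq)^{k+6}\exp(|w|)
\]
when $\re w=7/8$, and also when $7/8\leq\re w\leq2$ and $|\im w|\geq1$. The implied constant is independent of $t$, $q$ and $r$.
\end{lemma}

\begin{proof}
For $\iota\in\{0,1\}$ put
\[
D_\iota(w):=\sum_{\substack{N\neq0\\N\equiv r\ (\mathrm{mod}\ q)}}\sgn(N)^\iota\lambda\Big(\frac{N^2+h}t\Big)|N|^{-w},\qquad\theta_\iota(z):=\sum_{N\equiv r\ (\mathrm{mod}\ q)}N^\iota e(N^2z),
\]
where $N$ now runs over $\Z$. Then $D=(D_0+D_1)/2$, and all three series converge absolutely for $\re w>1$.

\smallskip\noindent\textbf{Step (1): an automorphic function.}
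By~\cite[Proposition 2.1]{Sh} we have $\theta_\iota(\gamma z)=j(\gamma,z)^{1+2\iota}\theta_\iota(z)$ for $\gamma\in\Gamma_1(4q^2)$. Take $M=4Ltq^2$ and $\kappa=k-\iota-1/2$. The function
\[
\Phi(z):=y^{(k+\iota)/2+1/4}f(tz)\overline{\theta_\iota(z)}
\]
then transforms under $\Gamma$ with the factor $J^{2\kappa}$. We have $y^{k/2}|f(tz)|\ll1$, and estimating $\theta_\iota$ term by term gives
\[
\Phi(z)\ll y^{1/4}+y^{-1/4}
\]
uniformly in $t,q,r$.

A coset in $\Gamma\backslash\mathrm{SL}_2(\Z)$ is determined by its bottom row modulo $M$. Hence there are at most $M^2$ cosets, and each has a representative $\gamma$ with bottom row in $[1,M]\times[0,M^2]$. For such $\gamma$, and for $z$ in the standard fundamental domain of $\mathrm{SL}_2(\Z)$, we have
\[
M^{-4}y^{-1}\ll\im\gamma z\leq y.
\]
Thus $|\Phi(\gamma z)|^2\ll M^2y^{1/2}$. Integrating and summing over the cosets shows that $\Phi\in\mathcal H_\kappa$ and $\|\Phi\|\ll M^2$.

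\smallskip\noindent\textbf{Step (2): the Poincar\'e series.}
Let $\Gamma_\infty$ be the group of integer translations. For $\re s>1$ set
\[
P_s(z):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}J(\gamma,z)^{-2\kappa}u_s(\gamma z),\qquad u_s(z):=y^se(hx)\exp(-2\pi|h|y).
\]
This series is majorised by the sum of $(\im\gamma z)^{\re s}\exp(-2\pi\im\gamma z)$ over $\Gamma_\infty\backslash\mathrm{SL}_2(\Z)$, which is bounded on $\mathbb H$. So $P_s$ is a holomorphic function of $s$ with values in $\mathcal H_\kappa$, and $\|P_s\|\ll M$ when $\re s$ stays in a compact subset of $(1,\infty)$. Differentiating $u_s$ gives
\[
(\Delta_\kappa+s(1-s))P_s=-4\pi|h|\big(s-\tfrac\kappa2\sgn h\big)P_{s+1}.
\]
For large $\re s$ it follows that
\begin{equation}\label{eq:resolvent}
I(s):=\langle P_s,\Phi\rangle=-4\pi|h|\big(s-\tfrac\kappa2\sgn h\big)\big\langle(\Delta_\kappa+s(1-s))^{-1}P_{s+1},\Phi\big\rangle.
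\end{equation}
By Lemma~\ref{lem:gap} the right-hand side is meromorphic in $\re s>5/8$. In the strip $5/8<\re s<5/4$ its only possible pole is a simple one at $s=3/4$.

The norm of the resolvent is the reciprocal of the distance from $s(1-s)$ to the spectrum of $-\Delta_\kappa$. Writing $s=\sigma+iv$, we have
\[
s(1-s)=\sigma(1-\sigma)+v^2-i(2\sigma-1)v.
\]
At $s=11/16$ this equals $55/256$, which lies strictly between $3/16$ and $15/64$. The distance is therefore bounded below by an absolute constant when $\sigma=11/16$, and also when $11/16\leq\sigma\leq5/4$ and $|v|\geq1/2$. In these two regions~\eqref{eq:resolvent} gives
\begin{equation}\label{eq:Ibound}
I(s)\ll M^3|s|.
\end{equation}

\smallskip\noindent\textbf{Step (3): unfolding.}
Put $w=2s-1/2$ and $w'=(w+k+\iota-1)/2$. For large $\re s$, unfolding $P_s$ and integrating over $x$ and then $y$ yields
\[
\frac{(4\pi)^{w'}t^{(k-1)/2}}{\Gamma(w')}I(s)=\sum_{\substack{N\equiv r\ (\mathrm{mod}\ q)\\N^2+h>0}}\lambda\Big(\frac{N^2+h}t\Big)\frac{N^\iota(N^2+h)^{(k-1)/2}}{(N^2+(h+|h|)/2)^{w'}}.
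\]
For $N\neq0$ and bounded $\re w$, the last fraction equals
\[
\sgn(N)^\iota|N|^{-w}\big(1+O((1+|w|)/N^2)\big).
\]
Also $\lambda((N^2+h)/t)\ll1+|N|^{1/2}$. The right-hand side thus differs from $D_\iota(w)$ by a function that is holomorphic in $\re w>0$ and is $O(|w|)$ for $3/4\leq\re w\leq2$.

It follows that $D$ continues to $\re w>3/4$, with at most a simple pole at $w=1$. The two regions in the lemma correspond to those in~\eqref{eq:Ibound}. Stirling's formula gives $1/\Gamma(w')\ll\exp(\pi|\im w|/4)$ there, and the stated bound follows.

\smallskip\noindent\textbf{Step (4): there is no pole.}
Fix $t$. For each $r_1$ modulo $t$ with $t\mid r_1^2+h$, the polynomial $((tx+r_1)^2+h)/t$ is an irreducible quadratic with integer coefficients. Applying Lemma~\ref{lem:upper} to each of them gives
\[
\sum_{1\leq N\leq Y}\Big|\lambda\Big(\frac{N^2+h}t\Big)\Big|=o(Y)\qquad(Y\to\infty).
\]
Hence $(w-1)D(w)\to0$ as $w\to1^+$, so the residue at $w=1$ is zero. No uniformity in $t$ is needed in this step.
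\end{proof}

\subsection{Proof of Proposition~\ref{prop:signed}}
Split the sum according to the root $u$ of $Q$ modulo $md$ to which $n$ is congruent. There are at most $md$ roots. Put
\[
N=2a_2n+a_1,\qquad t=4a_2m,\qquad q=2a_2md,\qquad r=2a_2u+a_1.
\]
Then $Q(n)/m=(N^2+h)/t$, and $n\equiv u\pmod{md}$ if and only if $N\equiv r\pmod q$. The terms with $N\geq1$ and $n\leq0$ have $N\leq a_1$, so including them costs $O(1)$. By Mellin inversion each root contributes
\[
\frac1{2\pi i}\int_{\re w=2}\sqrt\pi\,\exp(w^2/4)D(w)X^w\,dw+O(1).
\]
Lemma~\ref{lem:dirichlet} allows us to move the contour to $\re w=7/8$, where the integral is $O((tq)^{k+6}X^{7/8})$. This proves the proposition with $A=2k+13$.\qed

\section{The lower bound}\label{s:lower}

The main task of this section is to show that $\lambda$ is often bounded away from $0$ at the cofactor $Q(n)/m$.

\begin{proposition}\label{prop:lower}
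Let $\delta:=\beta/(200B)$. There is $\eta=\eta(f,Q)>0$ such that, uniformly for $m\leq X^\delta$ with $\rho(m)>0$,
\[
\#\{n\in\cA(m,X^{2\delta})\cap[X/2,X]:|\lambda(Q(n)/m)|\geq\eta\}\gg X_m.
\]
\end{proposition}

Throughout the proof we write $y=X^{2\delta}$, so that $y^B=X^{\beta/100}$. Note that $X_m\gg X^{1-\delta}/\log X$ by~\eqref{eq:V}.

\subsection{Removing the large primes}
The idea is to force a divisor $pp'>X^{1+\beta/4}$ into $Q(n)$, which leaves no room for a prime factor close to $X$. Let $\cP'$ be the set of primes in $(X^{1-5\beta/4},X^{1-9\beta/8}]$, and consider
\[
S:=\sum_{p\in\cP}\sum_{p'\in\cP'}\sum_{n\in\cA(mpp',y)}\Psi(n/X).
\]
We apply the weights $\xi_d^-$ of Lemma~\ref{lem:fund} to $Q(n)/(mpp')$. The primes $p$ and $p'$ exceed both $m$ and $y^B$, so
\[
S\geq X\widehat\Psi(0)g(m)\sum_{p\in\cP}g(p)\sum_{p'\in\cP'}g(p')\sum_d\xi_d^-g_m(d)-\sum_{d,p'}|\xi_d^-|\Big|\sum_{p\in\cP}E(mdp'p)\Big|.
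\]
By~\eqref{eq:mertens} the sums of $g(p)$ and $g(p')$ tend to positive limits. The first term is therefore $\gg Xg(m)V_m(y)\geq X_m$.

In the second term the integer $q=mdp'$ is at most $X^{1-\beta}$, determines $d$ and $p'$, and has no prime factor in $\cP$. By Lemma~\ref{lem:bilinear} this term is $O(X^{1-\beta/8})=o(X_m)$. Hence $S\gg X_m$.

Let $\mathcal N$ be the set of $n\in[X/2,X]$ that lie in $\cA(mpp',y)$ for some $p\in\cP$ and $p'\in\cP'$. Since $Q(n)\ll X^2$, each $n$ arises from $O(1)$ pairs $(p,p')$. Thus there is $c_1=c_1(Q)>0$ with
\begin{equation}\label{eq:N}
\#\mathcal N\geq c_1X_m.
\end{equation}
For $n\in\mathcal N$ we have $Q(n)/(mpp')\ll X^{1-\beta/4}$. All prime factors of $Q(n)/m$ therefore lie in $[y,X^{1-\beta/5}]$.

\subsection{Removing the small eigenvalues}
The number of $n\in\mathcal N$ for which $Q(n)/m$ is not square-free is
\[
\ll\sum_{y\leq p\leq X^{1-\beta/5}}\Big(\frac X{p^2}+1\Big)\ll X^{1-2\delta}+X^{1-\beta/5}=o(X_m).
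\]
Next suppose that $n\in\mathcal N$ and that a prime $p$ divides $Q(n)/m$. Then $n\in\cA(mp,y)$ and $mp\leq X^{1-\beta/10}$. By Lemma~\ref{lem:sieve} and~\eqref{eq:V}, the number of such $n$ for a given $p$ is
\[
\ll Xg(m)g(p)V_m(y)\ll X_m/p.
\]
Fix $\eta_0\in(0,1)$. Lemma~\ref{lem:primes}(2) and partial summation give
\[
\sum_{\substack{y\leq p\leq X\\|\lambda(p)|<\eta_0}}\frac1p\leq(\eta_0+o(1))\log\frac1{2\delta}.
\]
So $Q(n)/m$ has a prime factor with $|\lambda(p)|<\eta_0$ for at most $(c_2\eta_0+o(1))X_m$ elements $n\in\mathcal N$, where $c_2$ does not depend on $\eta_0$.

Choose $\eta_0<c_1/(2c_2)$. By~\eqref{eq:N}, at least $c_1X_m/3$ elements of $\mathcal N$ survive both removals. For these, $Q(n)/m$ is a product of at most $2/\delta$ distinct primes, each with $|\lambda(p)|\geq\eta_0$. This proves Proposition~\ref{prop:lower} with $\eta=\eta_0^{2/\delta}$.\qed

\subsection{Proof of Theorem~\ref{thm:moments}}
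It remains to sum over $m$. The following lemma will be used again in \S\ref{s:signs}.

\begin{lemma}\label{lem:summ}
Fix $\nu\geq0$ and $0<\epsilon<1$. With the convention $0^0=0$, we have
\[
\sum_{\substack{m<X^\epsilon\\\rho(m)>0}}|\lambda(m)|^\nu X_m\gg_\epsilon X\exp\Big(\sum_{p\leq X}\frac{\rho(p)(|\lambda(p)|^\nu-1)}p\Big).
\]
\end{lemma}

\begin{proof}
Let $F(m)=|\lambda(m)|^\nu g(m)$, so that $F(p)\leq2^{\nu+1}/p$. Let $\Pi$ be the product of the primes below $X^{\epsilon'}$, with $\epsilon'$ to be chosen. Then
\[
\sum_{m\mid\Pi}F(m)\log m\leq\sum_{p\mid\Pi}F(p)\log p\sum_{m\mid\Pi}F(m)\ll\epsilon'\log X\sum_{m\mid\Pi}F(m).
\]
If $\epsilon'$ is small in terms of $\epsilon$ and $\nu$, the divisors $m\geq X^\epsilon$ therefore carry at most half of $\sum_{m\mid\Pi}F(m)$. Hence
\[
\sum_{m<X^\epsilon}F(m)\geq\frac12\prod_{p\mid\Pi}(1+F(p))\gg_\epsilon\exp\Big(\sum_{p\leq X}F(p)\Big).
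\]
The lemma now follows from~\eqref{eq:V} and~\eqref{eq:mertens}.
\end{proof}

If $m<Z$ and $n\in\cA(m,Z)$, then $m$ is the largest divisor of $Q(n)$ made of primes below $Z$. Consequently the sets $\cA(m,Z)$ with $m<Z$ are disjoint, and
\begin{equation}\label{eq:factor}
\lambda(Q(n))=\lambda(m)\lambda(Q(n)/m)\qquad(m<Z,\ n\in\cA(m,Z)).
\end{equation}
Taking $Z=X^\delta$ and using Proposition~\ref{prop:lower}, we find that
\[
\sum_{n\leq X}|\lambda(Q(n))|^\nu\gg\eta^\nu\sum_{\substack{m<X^\delta\\\rho(m)>0}}|\lambda(m)|^\nu X_m.
\]
Lemma~\ref{lem:summ} gives the lower bound in~\eqref{eq:moments} for reduced $Q$, and Lemma~\ref{lem:reduce} extends it to all admissible $Q$. The upper bound is Lemma~\ref{lem:upper}. The remaining claims follow from~\eqref{eq:mertens} and Lemma~\ref{lem:primes}(3).\qed

\section{The signs}\label{s:signs}

\subsection{Start of the proof}
Define $\alpha\in(0,1)$ by $\alpha^{-C_0}=3/2$. Let $R$ be an integer, to be fixed later, with
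\begin{equation}\label{eq:R}
R\geq\max\Big\{\frac1\delta,\ \frac1{1-\alpha},\ 120(A+1)\Big\},
\end{equation}
and put $Z=X^{1/R^2}$. We let $X\to\infty$ with $R$ fixed. Implied constants are independent of $R$ until we say otherwise. For $m<Z$ with $\rho(m)>0$ define
\[
T_m:=\sum_{n\in\cA(m,Z)}W(n)\lambda(Q(n)/m),\qquad U_m:=\sum_{n\in\cA(m,Z)}W(n)|\lambda(Q(n)/m)|.
\]
The weight satisfies
\begin{equation}\label{eq:W}
0<W(n)\leq1,\qquad W(n)\gg1\ \ (X/2\leq n\leq X),\qquad W(n)\ll(X/n)^{10}\ \ (n\geq X).
\end{equation}
In particular,
\begin{equation}\label{eq:tail}
\sum_{\substack{n>X^2\\m\mid Q(n)}}W(n)\tau(Q(n)/m)^3\ll1.
\end{equation}
Since $Z\leq X^\delta$, Proposition~\ref{prop:lower} provides $c_3>0$, independent of $R$ and $m$, such that
\begin{equation}\label{eq:U}
U_m\geq c_3X_m.
\end{equation}

\subsection{Cancellation in the sifted sum}
Apply Lemma~\ref{lem:brun} to $b=Q(n)/m$ and use $|\lambda(b)|\leq\tau(b)$. This gives
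\begin{equation}\label{eq:T}
|T_m|\leq\sum_{d\in\cD}\Big|\sum_{\substack{n\geq1\\md\mid Q(n)}}W(n)\lambda(Q(n)/m)\Big|+\sum_{r>R}2^{-r}\sum_{n\in\cA(m,Z_r)}W(n)\tau(Q(n)/m)^3.
\end{equation}
By~\eqref{eq:R} every $d\in\cD$ is at most $X^{2/R}$, so $md\leq X^{3/R}$. Proposition~\ref{prop:signed} bounds the first term in~\eqref{eq:T} by
\[
O\big(X^{7/8+3(A+1)/R}\big)=O(X^{9/10})=o(X_m).
\]
In the second term we split the range $X<n\leq X^2$ dyadically. By Lemma~\ref{lem:div}, \eqref{eq:W} and~\eqref{eq:tail}, the sum over $n$ is
\[
\ll X_m\Big(\frac{\log X}{\log Z_r}\Big)^{C_0}=X_mR^{2C_0}(3/2)^{r-R}.
\]
The sum over $r$ converges, and we obtain
\[
T_m\ll\big(R^{2C_0}2^{-R}+o(1)\big)X_m.
\]
We now fix $R$ so large that, for all large $X$ and all $m<Z$ with $\rho(m)>0$,
\begin{equation}\label{eq:Tsmall}
|T_m|\leq c_3X_m/2.
\end{equation}
From here on the implied constants may depend on $R$.

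\subsection{Proof of Theorem~\ref{thm:signs}}
For either sign $\varepsilon\in\{1,-1\}$, the estimates~\eqref{eq:U} and~\eqref{eq:Tsmall} give
\[
\sum_{\substack{n\in\cA(m,Z)\\\varepsilon\lambda(Q(n)/m)>0}}W(n)|\lambda(Q(n)/m)|=\frac{U_m+\varepsilon T_m}2\geq\frac{c_3}4X_m.
\]
The terms with $n>X^2$ are negligible by~\eqref{eq:tail}. For the other terms, $Q(n)/m\leq X^5$ has at most $5R^2$ prime factors counted with multiplicity. Hence $|\lambda(Q(n)/m)|\leq2^{5R^2}$, and so
\[
\sum_{\substack{n\in\cA(m,Z)\\\varepsilon\lambda(Q(n)/m)>0}}W(n)\gg X_m.
\]
For each $m<Z$ with $\rho(m)\lambda(m)\neq0$ we use this with $\varepsilon=\pm\sgn\lambda(m)$. The sets $\cA(m,Z)$ are disjoint, so~\eqref{eq:factor} and Lemma~\ref{lem:summ} with $\nu=0$ yield
\[
\sum_{\substack{n\geq1\\\pm\lambda(Q(n))>0}}W(n)\gg\sum_{\substack{m<Z\\\rho(m)\lambda(m)\neq0}}X_m\gg X\exp\Big(-\sum_{\lambda(p)=0}\frac{\rho(p)}p\Big)\gg X.
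\]
The last step is Lemma~\ref{lem:primes}(1).

By~\eqref{eq:W}, the integers $n>HX$ contribute $O(XH^{-9})$ to the left-hand side for any $H\geq1$. Fixing a large $H$ and using $W\leq1$, we deduce that
\[
\#\{n\leq HX:\pm\lambda(Q(n))>0\}\gg X
\]
for both signs and all large $X$. This proves Theorem~\ref{thm:signs} for reduced $Q$, and Lemma~\ref{lem:reduce} gives the general case.\qed

\end{document}
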